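# Exact conductivity of the tight-binding bond percolation model with few missing bonds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical work suggests that the conductivity of three-dimensional quantum bond percolation grows like $p/(1-p)$ with the bond probability $p$, and that the current decays exponentially for $p$ close to one. We determine the behavior for $p\to1$ rigorously, for the whole band and up to times that exceed the mean free time by a power of $1/(1-p)$. The Kubo conductivity reaches a plateau $\sigma_*/(1-p)$, and we express $\sigma_*$ through the Green function of the cubic lattice. At high temperature the decay of the current is not exponential but has a $t^{-5}$ tail, whose amplitude we compute. We also derive the diffusion profile, the Einstein relation and the mean free path.

## I. Introduction

Percolation is the simplest description of a lattice from which a random part has been removed. Its classical conductivity has been studied for a long time [1]. If a quantum particle hops along the remaining bonds, interference matters, and most work has aimed at the threshold below which all states are localized [2].

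Transport well above this threshold was investigated by Schmidtke, Khodja and Gemmer [3]. They evaluated the Kubo formula on finite cubic samples and fitted the high-temperature conductivity by the heuristic law $0.41\,p/(1-p)$. They also found a mean free path close to $p^2/(1-p)$, a roughly exponential current decay at $p=0.9$, and numerical evidence for the Einstein relation.

On a formal level, dilute defects have long been described by a Boltzmann equation with the full scattering matrix of one defect [4]. Most proofs concern weak random potentials instead. There the Boltzmann equation is known on the scale of the mean free time [5], and diffusion is known for longer times [6,7]. Recent preprints report delocalization in the weakly disordered Anderson model [8,9] and propose a proof of diffusion for all times near a band edge [10].

The closest rigorous result for dilute defects is that of Eng and Erdős [11]. It treats smooth, sufficiently weak obstacles in the continuum for a fixed number of mean free times. None of these theorems covers percolation, where the disorder is discrete and each defect is as strong as the hopping itself.

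Here we prove the Boltzmann description for bond percolation up to times $q^{-1-\kappa}$, where $q=1-p$ and $\kappa>0$ is fixed. This is long enough for the Kubo integral to reach its plateau, which we compute exactly. The band edges and van Hove energies are included. The results are asymptotic in $q$, and the limit $t\to\infty$ at fixed $p$ is not treated.

We use no diagrammatic expansion. From Black, Drogin and Hernández [7] we take the idea of controlling recollisions by a variance bound and a self-consistent equation for the Green function. The approximation of the mean Green function by a T-matrix self-energy is familiar from alloy theory [12]. Our a priori bound uses only the rarity of the defects, and we obtain the kinetic equation by comparing the evolutions with and without a single bond.

Section II introduces the model and solves the problem of one missing bond. Section III shows that recollisions are negligible. The current dynamics and the conductivity follow in Sec. IV, and the Einstein relation and the mean free path in Sec. V. Section VI compares the results with Ref. [3], and Sec. VII concludes.

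## II. The percolation model and a single missing bond

Each bond $b=\{x,y\}$ of $\mathbb Z^3$ is, independently, missing ($\xi_b=1$) with probability $q$ and present ($\xi_b=0$) otherwise. The hopping amplitude, the lattice constant, the charge and $\hbar$ are set to one. The Hamiltonian is
$$H=H_0+V,\qquad V=\sum_b\xi_bV_b,\qquad V_b=-|u_+\rangle\langle u_+|+|u_-\rangle\langle u_-|. \tag{1}$$
Here $H_0$ is the adjacency operator of $\mathbb Z^3$ and $u_\pm=(\delta_x\pm\delta_y)/\sqrt2$. The projection onto the two sites of $b$ is $P_b=V_b^2$. For every configuration the spectrum lies in $I=[-6,6]$.

The disorder average is $\mathbb E$. The trace per site, $\tau(A)=\mathbb EA_{00}$, is cyclic on translation-covariant operators. The letters $C,c$ denote positive absolute constants, and $q$ is always sufficiently small.

### A. The clean lattice

We identify functions of the momentum $k$ with translation-invariant operators and normalize $\int dk=1$. Thus $H_0=\varepsilon(k)=2\sum_j\cos k_j$, and the velocity is $v=\nabla\varepsilon$. With $\nu_E(dk)=\delta(\varepsilon(k)-E)\,dk$, put
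$$\rho(E)=\int d\nu_E,\qquad \Phi(E)=\int v_1^2\,d\nu_E=\frac13\int_{|E|}^6e\,\rho(e)\,de. \tag{2}$$
The last form follows from an integration by parts in $k_1$. The density of states $\rho$ is positive inside the band.

Up to a phase, $(e^{-itH_0})_{0x}$ is the product of the Bessel functions $\mathrm J_{x_j}(2t)$. These obey $|\mathrm J_n(s)|\le Cs^{-1/4}\big|s-|n|\big|^{-1/4}$. For $s>|n|$ this is in Ref. [13], and for $s<|n|$ it follows from the van der Corput bounds $Cs^{-1/3}$ and $C/(|n|-s)$. Hölder's inequality on dyadic time intervals gives
$$\sup_x\int_s^\infty|(e^{-itH_0})_{0x}|\,dt\le Cs^{-1/2}. \tag{3}$$

Hence the entries of
$$R^0(z)=(H_0-z)^{-1}=i\int_0^\infty e^{itz}e^{-itH_0}dt$$
are bounded and Hölder continuous with exponent $1/4$ on $\operatorname{Im}z\ge0$, uniformly in the sites. The same holds for the Fourier coefficients $\pi^{-1}\operatorname{Im}R^0_{0x}(E)$ of $\nu_E$.

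We write $G=R^0_{00}$. At the band edges $G(\pm6)=\mp W/2$, where $W=0.50546\ldots$ is Watson's integral [14].

### B. One missing bond

Let $h_b=H_0+V_b$ and $R^b=(h_b-z)^{-1}$. Reflection symmetry decouples $u_+$ from $u_-$, and the nearest-neighbor entry of $R^0$ is $(1+zG)/6$. Therefore $R^b=R^0-R^0\mathsf T_b^0R^0$ with $\mathsf T_b^0=\sum_\pm T_\pm|u_\pm\rangle\langle u_\pm|$, where
$$T_\pm=\mp\frac1{\Delta_\pm},\qquad \Delta_\pm=1\mp\langle u_\pm,R^0u_\pm\rangle=\frac56\mp\Big(1\pm\frac z6\Big)G(z). \tag{4}$$

The functions $\Delta_\pm$ have no zeros on $\operatorname{Im}z\ge0$. A zero outside $I$ would be an eigenvalue of $h_b$. Inside the band $\operatorname{Im}\Delta_\pm\ne0$, and at the edges the values are $5/6$ and $5/6+W$.

We use Wiener's theorem in its weighted form [15]. If $\tilde f$ is the Laplace transform of $f\in L^1(\mathbb R_+,(1+t)^{1/4}dt)$ and $1+\tilde f$ has no zero in the closed half-plane, then $(1+\tilde f)^{-1}-1$ is the transform of a function in the same space. Since $\langle u_\pm,R^b\delta_x\rangle=\langle u_\pm,R^0\delta_x\rangle/\Delta_\pm$, Eq. (3) yields
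$$\sup_x\int_0^\infty(1+t)^{1/4}\|P_be^{-ith_b}\delta_x\|\,dt\le C. \tag{5}$$
So the wave operator $\Omega_b=\lim_{t\to\infty}e^{itH_0}e^{-ith_b}$ exists and is an isometry. On finitely supported vectors,
$$\Omega_b\phi=\phi-i\int_0^\infty e^{isH_0}V_be^{-ish_b}\phi\,ds. \tag{6}$$

### C. The collision operator

For $E=\varepsilon(k)$ define
$$(\mathcal Bg)(k)=\int w_E(k,k')\,[g(k)-g(k')]\,\nu_E(dk'), \tag{7}$$
$$w_E(k,k')=8\pi\sum_{j=1}^3\Big|T_+(E)\cos\frac{k_j}2\cos\frac{k_j'}2+T_-(E)\sin\frac{k_j}2\sin\frac{k_j'}2\Big|^2 .$$
The operator $-\mathcal B$ is bounded and symmetric, and it generates a jump process on each energy shell. For every bounded $a(k)$ we have, entry by entry,
$$i\sum_b[V_b,\Omega_b^*a\,\Omega_b]=-\mathcal Ba. \tag{8}$$

To see this, note that the left side is translation invariant. Its integral against a trigonometric polynomial $g$ is the sum of $\operatorname{Tr}\big(a\,i\Omega_b[g,V_b]\Omega_b^*\big)$ over one bond of each direction. In momentum space, Eq. (6) reads
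$$\widehat{\Omega_b\phi}(k)=\hat\phi(k)-\sum_\pm T_\pm(E)\,\hat u_\pm(k)\,\langle u_\pm,R^0(E)\phi\rangle .$$
In particular $\widehat{\Omega_bV_bu_\pm}=T_\pm\hat u_\pm$. Using $R^0-R^{0*}=2\pi i\,\delta(H_0-E)$, we find that the finite-rank operator $i\Omega_b[g,V_b]\Omega_b^*$ has the diagonal kernel
$$2g(k)\sum_\pm\operatorname{Im}T_\pm\,|\hat u_\pm(k)|^2+2\pi\int\Big|\sum_\pm T_\pm\hat u_\pm(k)\overline{\hat u_\pm(k')}\Big|^2g(k')\,\nu_E(dk').$$
This vanishes for $g=1$, which identifies the first term as the loss term. The sum over directions is thus $-(\mathcal Bg)(k)$, and the symmetry of $\mathcal B$ gives (8).

## III. Preliminary investigation of recollisions

We consider times up to $1/\eta$, where
$$\eta=q/\Lambda,\qquad \log(1/q)\le\Lambda\le1/q .$$
The symbol $\mathcal E$ stands for any quantity bounded in modulus by $C\Lambda^Cq^c$. A quantity bounded by $C\Lambda^C(L^Cq^c+L^{-c})$ for all $L\ge1$ is of this type, as one sees by taking $L$ to be a small power of $1/q$.

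Given a bond $b$, the superscripts "off" and "on" mean that $b$ is forced to be missing or present. All other bonds stay random.

**Proposition.** *Uniformly in $b$ and $x$,*
$$\eta\int_0^{1/\eta}\mathbb E\,\big\|e^{-itH^{\rm off}}\delta_x-e^{-itH^{\rm on}}\Omega_b\delta_x\big\|\,dt=\mathcal E. \tag{9}$$

Thus a missing bond acts in the random lattice as it does in the clean one.

For the proof put $z=E+i\eta$ and $R=(H-z)^{-1}$, and regard $E$ as an additional random variable, uniform on $I$. We use two terms for a random variable $Z$:

- $Z$ is *small* if the mean of $\min(1,|Z|)$ is $\mathcal E$.
- $Z$ is *tame* if $\operatorname{Prob}(|Z|>L)\le C\Lambda^CL^{-c}$ for all $L\ge1$.

Sums and products of tame variables are tame. Sums and positive powers of small variables are small, and so is the product of a small and a tame variable. Resolvent entries are tame, since for every configuration the spectral theorem gives
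$$\int_I|R_{xy}|\,dE\le C\log(1/\eta)\le C\Lambda. \tag{10}$$
Passing from $R$ to $R^{\rm on}$ preserves smallness, because it conditions on an event of probability $p\ge1/2$.

Throughout, $\phi=\delta_x\pm\delta_y$ and $\psi=R\phi$. All bounds are uniform in $x$ and $y$.

### A. A priori bounds

Put $n_b=\|P_b\psi^{\rm off}\|+\|P_b\psi^{\rm on}\|$ and $Q=q\sum_b\mathbb En_b^2$. Then
$$Q\le2\,\mathbb E\sum_b\xi_b\|P_b\psi\|^2+Cq\,\mathbb E\|\psi\|^2 .$$
We have $\int_{\mathbb R}RR^*dE=\pi/\eta$ and $\tau(\sum_b\xi_bP_b)=6q$. Cyclicity therefore gives
$$\int_IQ\,dE\le C\Lambda. \tag{11}$$

Next we show that the kinetic energy stays close to the total energy. Let $\mu$ be the probability measure on $I^2$ with $\int f(e)g(e')\,d\mu=\tau(f(H)g(H_0))$. It is the joint spectral measure of left multiplication by $H$ and right multiplication by $H_0$.

For covariant unitary $U$ we have $|\tau(UV)|\le\mathbb E\|V\delta_0\|\le6q$. Differentiating $\tau(e^{itH_0}e^{-itH})$, we obtain
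$$\tfrac12\mathbb E\|(e^{-itH}-e^{-itH_0})\delta_0\|^2=\int[1-\cos t(e-e')]\,d\mu\le6q|t|. \tag{12}$$
The integral is also at most $\min(72t^2,2)$. The identity $|u|=\frac2\pi\int_0^\infty(1-\cos tu)\,t^{-2}dt$ now gives $\int|e-e'|\,d\mu\le Cq\log(1/q)$. Hence
$$\int_I\mathbb E\langle\psi,|H_0-z|\psi\rangle\,dE\le4\int_I dE\int\frac{|e-z|+|e-e'|}{|e-z|^2}\,d\mu\le C\Lambda^2. \tag{13}$$

Such a wave cannot concentrate on few sites. Let $S$ be a finite set. Splitting the time integral for $R^0$ at $t=|S|^{2/3}$ and using (3), we get $\|1_SR^0(\zeta)1_S\|\le C|S|^{2/3}$ for all $\operatorname{Im}\zeta>0$. Moreover,
$$|H_0-z|^{-1}\le5\sum_{j\ge0,\ 2^j\eta\le13}\operatorname{Im}R^0(E+i2^j\eta),$$
and this sum has at most $C\Lambda$ terms. It follows that
$$\|1_S\psi\|^2\le C\Lambda\,|S|^{2/3}\langle\psi,|H_0-z|\psi\rangle. \tag{14}$$

### B. Fluctuations of the Green function

Rare resonances can make $m=\langle\phi,R\phi\rangle$ large. We therefore work with $Y=(1-im)^{-1}$. Since $\operatorname{Im}m=\eta\|\psi\|^2$, we have $|Y|\le1$ and $\|Y\psi\|^2\le1/\eta$.

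Write $\partial_bY=Y^{\rm off}-Y^{\rm on}=iY^{\rm off}Y^{\rm on}(m^{\rm off}-m^{\rm on})$. The resolvent identity and the symmetry $R_{xy}=R_{yx}$ give
$$|\partial_bY|\le\min\big(2,\ \|P_b\psi^{\rm off}\|\,\|P_bY^{\rm on}\psi^{\rm on}\|\big).$$

Let $S$ be the set of sites where $|Y\psi|>\delta$. We use the first bound for bonds that meet $S^{\rm on}$ and the second for all others. This yields
$$\mathcal I:=q\sum_b\mathbb E|\partial_bY|^2\le2\delta^2Q+48q\,\mathbb E|S|.$$
Since $|S|\le(\delta^2\eta)^{-1}$, Eq. (14) implies
$$\delta^2|S|\le C\Lambda(\delta^2\eta)^{-2/3}\langle\psi,|H_0-z|\psi\rangle .$$
With (11), (13) and the choice $\delta=q^{1/16}$ we arrive at
$$\int_I\mathcal I\,dE\le C\Lambda^4\big(\delta^2+q^{1/3}\delta^{-10/3}\big)\le C\Lambda^4q^{1/8}. \tag{15}$$

The Efron–Stein inequality [16] states that $\operatorname{Var}Y\le pq\sum_b\mathbb E|\partial_bY|^2$. So $Y-\mathbb EY$ is small.

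Let a prime denote an independent configuration at the same energy. Then $m-m'=-i(1-im)(1-im')(Y-Y')$ is small. By polarization, so is $R_{xy}-R'_{xy}$.

### C. The typical value of the Green function

The T-matrix of $b$ in the random lattice is $\mathsf T_b=V_b-V_bR^{\rm off}V_b$. It is tame, has $\operatorname{Im}\mathsf T_b\le0$, and satisfies
$$V_bR^{\rm off}=\mathsf T_bR^{\rm on},\qquad \mathsf T_b=(V_b+P_bR^{\rm on}P_b)^{-1}\ \text{ on }\operatorname{ran}P_b. \tag{16}$$
Hence $\mathsf T_b-\mathsf T_b'=\mathsf T_b(R'^{\,\rm on}-R^{\rm on})\mathsf T_b'$ is small.

By Fubini's theorem we can fix the primed configuration so that this difference stays small. Then $\mathsf T_b'$ depends only on $E$, and it is tame by (10). The reflection $u_\pm\mapsto\pm u_\pm$ preserves the law of $\mathsf T_b$, so we may drop the off-diagonal part of $\mathsf T_b'$ in this basis.

Call the resulting matrix $\Sigma_b$, and carry it to all bonds by lattice symmetries. Then $K=1+\|\Sigma_b\|$ is tame, and
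$$\epsilon=\big[\mathbb E\min(1,\|\mathsf T_b-\Sigma_b\|)^2\big]^{1/2}$$
is small and independent of $b$. The sum over bonds has the form $\Sigma=\sum_b\Sigma_b=\alpha+\beta H_0$, with $|\alpha|,|\beta|\le6K$ and $\operatorname{Im}\Sigma\le0$.

We discard the energies with $K>q^{-1/2}$ or $|E|>6-Cq^{1/2}$, which have measure $\mathcal E$. For the others,
$$M:=(H_0+q\Sigma-z)^{-1}=\frac{R^0(\tilde z)}{1+q\beta},\qquad \tilde z=\frac{z-q\alpha}{1+q\beta}=z+O(q^{1/2}).$$
The number $(1+q\beta)(e-\tilde z)$ has imaginary part at most $-\eta$ for all $e\in I$. Taking $e=\operatorname{Re}\tilde z$ shows that $\operatorname{Im}\tilde z>0$. Thus $M_{xy}=R^0_{xy}(z)+O(q^{1/8})$.

In particular, $\chi=M^*\phi$ satisfies $\|\chi\|_\infty\le C$ and $\eta\|\chi\|^2\le\operatorname{Im}\langle\phi,M\phi\rangle\le C$.

Averaging the equation $(H-z)Y\psi=Y\phi$ gives
$$M^{-1}\mathbb E[Y\psi]=\mathbb E[Y]\,\phi-q\sum_br_b,$$
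where $r_b\in\operatorname{ran}P_b$ is
$$r_b=\mathbb E[\partial_bY\,V_b\psi^{\rm off}]+\mathbb E[Y^{\rm on}(V_b\psi^{\rm off}-\Sigma_b\psi^{\rm on})]-q\Sigma_b\mathbb E[Y^{\rm off}\psi^{\rm off}-Y^{\rm on}\psi^{\rm on}].$$
For the middle term we use
$$\|V_b\psi^{\rm off}-\Sigma_b\psi^{\rm on}\|\le K\min(1,\|\mathsf T_b-\Sigma_b\|)\,n_b .$$
This follows from (16) if $\|\mathsf T_b-\Sigma_b\|\le1$, and from the triangle inequality otherwise.

Pairing the averaged equation with $\chi$ and applying the Cauchy–Schwarz inequality, we find
$$\big|\mathbb E[Y(m-\langle\phi,M\phi\rangle)]\big|\le CQ^{1/2}\big[\mathcal I^{1/2}+K(\epsilon+q)\Lambda^{1/2}\big].$$
The right side is small by (11) and (15).

Let $m_0$ and $Y_0$ be the values for the clean lattice. Then $\mathbb EY-Y_0=iY_0\,\mathbb E[Y(m-m_0)]$ is small. Hence $Y-Y_0$, $m-m_0$ and $R_{xy}-R^0_{xy}$ are small.

By (16), $\mathsf T_b-\mathsf T_b^0$ is small as well. Since $R^{\rm off}=R^{\rm on}-R^{\rm on}\mathsf T_bR^{\rm on}$, we conclude that
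$$R^{\rm on}_{xy}-R^0_{xy}\quad\text{and}\quad R^{\rm off}_{xy}-R^b_{xy}\quad\text{are small.} \tag{17}$$

### D. Return to the time domain

Consider
$$\zeta_t=e^{-itH^{\rm off}}\delta_x-e^{-itH^{\rm on}}\Big[\delta_x-i\int_0^te^{isH^{\rm on}}V_be^{-ish_b}\delta_x\,ds\Big]. \tag{18}$$
Its transform $\Xi=i\int_0^\infty e^{itz}\zeta_t\,dt$ can be written in two ways:
$$\Xi=(R^{\rm off}-R^{\rm on}+R^{\rm on}V_bR^b)\delta_x=R^{\rm on}V_b(R^b-R^{\rm off})\delta_x. \tag{19}$$

Let $\mathcal G\subset I$ be the random set of energies at which all differences (17) with indices in $b\cup\{x\}$ have modulus at most $\delta$. By Markov's inequality we can choose $\delta=C\Lambda^Cq^c$ such that $\mathbb E|I\setminus\mathcal G|\le12\delta$. We may assume $\delta<1$, since (9) is trivial otherwise.

On $\mathcal G$, the second form of (19) and $\eta R^*R=\operatorname{Im}R$ give $\eta\|\Xi\|^2\le C\delta^2$. On the rest of the real line, the first form gives
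$$\eta\|\Xi\|^2\le C\sum_{y\in b\cup\{x\}}\big(\operatorname{Im}R^{\rm off}_{yy}+\operatorname{Im}R^{\rm on}_{yy}\big).$$

Each term has total integral $\pi$, as does its counterpart $\operatorname{Im}R^b_{yy}$ or $\operatorname{Im}R^0_{yy}$. The two differ by at most $\delta$ on $\mathcal G$. Their integrals over $\mathbb R\setminus\mathcal G$ therefore differ by at most $12\delta$.

The counterparts are Poisson integrals of bounded densities on $I$. Their integrals over $\mathbb R\setminus\mathcal G$ are thus at most $C|I\setminus\mathcal G|+C\eta^{1/2}$. By Plancherel's theorem,
$$\eta\int_0^\infty e^{-2\eta t}\,\mathbb E\|\zeta_t\|^2dt=\frac\eta{2\pi}\,\mathbb E\int_{\mathbb R}\|\Xi\|^2dE=\mathcal E .$$

Finally, (5), (6) and (12) show that the bracket in (18) differs from $\Omega_b\delta_x$ by at most $C[q^{1/4}+(1+t)^{-1/4}]$ in mean norm. This proves (9). ∎

## IV. Current dynamics and conductivity

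The current is $J=i[H,X_1]$, where $X$ is the position operator. We write $A(t)=e^{itH}Ae^{-itH}$ and study
$$j_F(t)=\tau\big(F(H)J(t)J\big),\qquad \sigma_F(t)=\int_0^tj_F(s)\,ds. \tag{20}$$
For $F=1$ we omit the subscript. Then $\sigma$ is the dimensionless high-temperature conductivity of Ref. [3] in infinite volume. Other weights $F$ select an energy window.

Define the total scattering rate and the transport rate by
$$\Gamma(E)=6\pi\rho(E)\sum_\pm\Big(1\pm\frac E6\Big)^2|T_\pm(E)|^2,\qquad \gamma=\Gamma-\pi\Phi\operatorname{Re}\big(T_+\overline{T_-}\big). \tag{21}$$

**Theorem 1.** *There is $\kappa>0$ such that the following holds for all sufficiently small $q$. If $|F|\le1$, $F$ has Lipschitz constant at most one, and $0\le t\le q^{-1-\kappa}$, then*
$$\Big|j_F(t)-\int_IF\,\Phi\,e^{-q\gamma t}\,dE\Big|\le Cq^{2\kappa}, \tag{22}$$
$$\Big|q\,\sigma_F(t)-\int_IF\,\frac\Phi\gamma\,dE\Big|\le C\big[q^\kappa+(1+qt)^{-4}\big]. \tag{23}$$
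*In particular, for $q^{-1}\ll t\le q^{-1-\kappa}$,*
$$\sigma(t)=\frac{\sigma_*+o(1)}{1-p},\qquad \sigma_*=\int_{-6}^6\frac{\Phi(E)}{\gamma(E)}\,dE\in(0,\infty). \tag{24}$$

We prove this through a kinetic equation. We include a spatial wave vector $\theta$, which is needed in Sec. V.

### A. The kinetic equation

Let $A=e^{i\theta\cdot X}a(k)$ with $|a|\le2$ and $|\theta|\le\Lambda q$. By translation invariance, $\mathbb EA(t)=e^{i\theta\cdot X}a_t(k)$ with $|a_t|\le2$. The exact equation of motion is
$$\partial_t\mathbb EA(t)=i[H_0,\mathbb EA(t)]+iq\sum_b[V_b,B_b(t)],\qquad B_b(t)=\mathbb E\,e^{itH^{\rm off}}Ae^{-itH^{\rm off}}. \tag{25}$$
The first term multiplies $a_t$ by $i[\varepsilon(k+\theta)-\varepsilon(k)]=i\theta\cdot v+O(|\theta|^2)$.

In the second term we apply (9) on both sides of $A$. The operator $\mathbb E\,e^{itH^{\rm on}}Ae^{-itH^{\rm on}}$ differs from $\mathbb EA(t)$ by at most $4q$ in norm. Hence every entry of
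$$B_b(t)-\Omega_b^*\,e^{i\theta\cdot X}a_t\,\Omega_b$$
has modulus $\mathcal E$ on average over $0\le t\le1/\eta$.

The $(0,x)$ entry of $\sum_b[V_b,B_b]$ consists of twelve entries of the operators $B_b$. Their bonds and sites lie within distance $|x|+1$ of the origin. For these, (5), (6) and $\||X|e^{isH_0}\delta_0\|=\sqrt6\,|s|$ give
$$\|(e^{-i\theta\cdot X}-1)\Omega_b\delta_y\|\le C\big[|\theta|(1+|x|)\big]^{1/4}.$$
We may therefore drop the factor $e^{i\theta\cdot X}$ and use (8). The result is
$$\partial_ta_t=\mathcal La_t+qf_t,\qquad \mathcal L=i\theta\cdot v-q\mathcal B, \tag{26}$$
where the remainder and its Fourier coefficients obey
$$\|f_t\|_{L^2}\le C\Lambda^2,\qquad \eta\int_0^{1/\eta}|(f_t)_{0x}|\,dt\le(1+|x|)\,\mathcal E. \tag{27}$$
For the first bound, note that each of the twelve terms, as a function of $x$, is up to phases a row or a column of a single $B_b$. This follows from translation covariance.

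### B. Removing the remainder

We claim that, for $g=1$ or $g=v_1$ and $t\le1/\eta$,
$$\int g\,\big(a_t-e^{t\mathcal L}a\big)\,dk=\mathcal E. \tag{28}$$
Put $g_s=e^{s\mathcal L}g$. By the symmetry of $\mathcal B$, the left side equals $q\int_0^tds\int g_{t-s}f_s\,dk$. To use (27) we need some regularity of $g_s$.

The average of $\cos k_j$ over a shell is $E/6$, so the loss rate in (7) is $\Gamma(E)$. Freeze $E$ and define, on the whole Brillouin zone,
$$\mathcal B_Eg=\Gamma(E)g-\int w_E(\cdot,k')g(k')\,\nu_E(dk'),\qquad g_s^E=e^{s(i\theta\cdot v-q\mathcal B_E)}g .$$
On the shell $\varepsilon=E$ we have $g_s^E=g_s$. There the evolution is a contraction in the supremum norm, by the Feynman–Kac formula for the jump process.

The gain term is thus a trigonometric polynomial of degree one with bounded coefficients. Duhamel's formula around $e^{s(i\theta\cdot v-q\Gamma(E))}$, together with $s|\theta|\le\Lambda^2$, gives $\|g_s^E\|_{C^2}\le C\Lambda^5$.

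In three dimensions $C^2$ functions have summable Fourier coefficients. By Sec. II,
$$\|(\mathcal B_E-\mathcal B_{E'})g_s^E\|_\infty\le C\Lambda^5|E-E'|^{1/4}.$$
Contractivity on the shell $E'$ then gives $|g_s^E-g_s^{E'}|\le C\Lambda^6|E-E'|^{1/4}$ on that shell. Altogether,
$$|g_s(k)-g_s(k')|\le C\Lambda^6|k-k'|^{1/4}.$$

Now replace $g_s$ by its Fejér mean of order $L$. This has at most $CL^3$ nonzero coefficients, all bounded, and it differs from $g_s$ by at most $C\Lambda^6L^{-1/4}$. By (27), the left side of (28) is bounded by $C\Lambda^C(L^4q^c+L^{-1/4})$ for every $L\ge1$. This proves (28).

### C. Evaluation

We have $\tau((J-v_1)^2)=2q$, and
$$\tau\big(|F(H)-F(H_0)|^2\big)\le\int|e-e'|^2d\mu=\tau(V^2)=6q .$$
Choosing $\theta=0$ and $a=F(\varepsilon)v_1$ therefore gives $j_F(t)=\int v_1a_t\,dk+O(q^{1/2})$.

The only part of $w_E$ that is odd in $k_1'$ is $4\pi\operatorname{Re}(T_+\overline{T_-})\sin k_1\sin k_1'$. So the velocity is an exact eigenfunction on each shell:
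$$\mathcal Bv=\gamma(\varepsilon)\,v. \tag{29}$$
By (28), the left side of (22) is $\mathcal E$. We take $\Lambda=q^{-\kappa}$ with $\kappa$ so small that this error and the error in (28) are at most $Cq^{2\kappa}$. This proves (22).

Jensen's inequality gives $\Phi\le4\rho(1-E^2/36)$, and (21) gives $\Gamma\ge12\pi\rho(1-E^2/36)|T_+T_-|$. Hence $|\gamma-\Gamma|\le\Gamma/3$. It follows that $c\rho\le\gamma\le C\rho$, so $\sigma_*$ is finite and positive.

The rate $\gamma$ vanishes only at the band edges. As $e=6-|E|\to0$,
$$\rho\sim\frac{e^{1/2}}{4\pi^2},\qquad \Phi\sim\frac{e^{3/2}}{3\pi^2},\qquad \gamma\sim\gamma_0e^{1/2},\qquad \gamma_0=\frac6{\pi(5/6+W)^2}\approx1.07 .$$
The limiting correlation function thus has the tail
$$j_*(s):=\int_I\Phi\,e^{-\gamma s}dE\sim\frac{32}{\pi^2(\gamma_0s)^5},\qquad s\to\infty. \tag{30}$$
Integrating (22) and using (30) proves (23), and hence (24). ∎

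By (22), the true correlation $j(t)$ follows the power law (30), with $s=qt$, for $1\ll qt\ll q^{-2\kappa/5}$. In the dilute limit the Drude law is exact at each energy, but it fails for the high-temperature current, however close $p$ is to one.

## V. Einstein relation and mean free path

Let $P_t(x)=\mathbb E|(e^{-itH})_{x0}|^2$. From $X_1(t)\delta_0=\int_0^tJ(s)\delta_0\,ds$ one has the familiar identity
$$\frac12\frac d{dt}\sum_xx_1^2P_t(x)=\sigma(t). \tag{31}$$
By Theorem 1, the variance is asymptotic to $2\sigma_*t/q$ on the plateau. The variance alone does not show that the particle diffuses, so we determine the whole distribution.

**Theorem 2.** *Let $q\to0$ and $qt\to\infty$ with $t\le q^{-1-\kappa}$. Then, for every $y\in\mathbb R^3$,*
$$\sum_xP_t(x)\,e^{i\sqrt{q/t}\;y\cdot x}\longrightarrow\int_I\rho(E)\,e^{-D(E)|y|^2}dE,\qquad D=\frac\Phi{\rho\gamma}. \tag{32}$$

For the proof, apply (28) with $a=g=1$ and $\theta=\sqrt{q/t}\,y$. Put $s=qt$. Up to $O(q^{2\kappa})$, the left side of (32) is the characteristic function of $s^{-1/2}\int_0^sv(k_r)\,dr$. Here $k_r$ is the jump process generated by $-\mathcal B$, started from the uniform distribution.

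Condition on a regular energy $E$ inside the band. The process is then stationary with law $\nu_E/\rho$. It is also ergodic, because $T_\pm\ne0$ and so $w_E(k,\cdot)$ vanishes at no more than one point. By (29),
$$\int_0^sv(k_r)\,dr+\frac{v(k_s)-v(k_0)}{\gamma(E)}$$
is a martingale with stationary ergodic increments, bounded over unit times. Its covariance per unit time is $2D(E)$ times the identity. The central limit theorem for such martingales [17] gives the limit $e^{-D(E)|y|^2}$. Dominated convergence in $E$ proves (32). ∎

Each energy thus diffuses with constant $D(E)/q$. Comparison with (23) shows that its contribution to the conductivity is $\rho(E)D(E)/q$. This is the Einstein relation, energy by energy. Since $D(E)$ is positive inside the band and vanishes at the edges, the full profile is a mixture of Gaussians and is not itself Gaussian. A mixture of this form also appears at weak coupling [6].

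In Ref. [3] the mean free path $\ell$ is the growth of the standard deviation up to the time at which (31) reaches 90% of its final value. We take the plateau $\sigma_*/q$ as that value. By (22), $q\sigma(s/q)$ converges uniformly on bounded intervals to the strictly increasing function $\int_0^sj_*$. Let $s_*$ be the point where this function equals $0.9\,\sigma_*$. Then
$$\lim_{p\to1}(1-p)\,\ell=\Big[2\int_0^{s_*}(s_*-s)\,j_*(s)\,ds\Big]^{1/2}. \tag{33}$$

## VI. Comparison with the numerical results

Equations (24) and (33) establish the divergence $1/(1-p)$ that was proposed in Ref. [3] for the conductivity and the mean free path. They also replace the fitted and heuristic prefactors by exact expressions, which involve only the Green function $G$. That function is known in closed form [14].

The following numbers are rough hand estimates and are not part of the theorems. At the band center $G\approx0.448i$ and $\Phi\approx0.33$, so $\Gamma\approx6.0$ and $\gamma\approx6.7$. The difference is the vertex correction, which arises from the interference of the even and odd channels. A coarse quadrature of (24) gives $\sigma_*\approx0.5$. This is of the same size as the coefficient $0.41$, which was fitted over a wide range of $p$.

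In the application to alloys in Ref. [3], the current correlation at the Fermi energy $E_F$ was replaced by its average over the band. For dilute missing bonds, Eq. (23) makes this step unnecessary. For a narrow energy window the coefficient is $D(E_F)$ in place of $\sigma_*$.

## VII. Summary and conclusion

We derived the transport properties of dilute quantum bond percolation on the cubic lattice from the Schrödinger dynamics, up to times $(1-p)^{-1-\kappa}$. The conductivity reaches the plateau $\sigma_*/(1-p)$, with $\sigma_*$ given by (4), (21) and (24). The current relaxes exponentially at each energy, while the band edges produce a $t^{-5}$ tail at high temperature. The particle diffuses, the Einstein relation holds at each energy, and the mean free path is given by (33).

The exponent $\kappa$ is small and was not optimized. Our argument does not show that the plateau persists for infinite times at fixed $p$. It also does not address the strong scattering near $p\approx0.6$, where a Gaussian decay was observed in Ref. [3].
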